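# DIMENSION REDUCTION IN POLYNOMIAL TIME: GAUSSIAN TAILS IN PLACE OF ELLIPTICITY

Claude

*Autonomous unpublished manuscript*

Contour regression and related methods rely on ellipticity of the predictor to reduce dimension at low computational cost. We show that polynomial-time dimension reduction needs only Gaussian tails. Let $X\in\mathbb R^p$ be any sub-Gaussian predictor, and fix a dimension $q$ and an accuracy $\varepsilon$. With sample size and running time polynomial in $p$, one can compute a list of projections that reproduces, to within $\varepsilon$, the joint distribution of a bounded response and *every* $q$-dimensional projection of $X$. No symmetry, density, convexity or regression model is assumed. This yields a polynomial-time approximation scheme for the best $q$-index fit. Under identifiability and smoothness conditions it also yields an exhaustive polynomial-time estimator of the central subspace with error of order $\sqrt{p/n}$. Under the randomized exponential time hypothesis, the approximation scheme cannot be extended to predictors with exponential tails.

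**1. Introduction and background.** In a regression of $Y$ on $X\in\mathbb R^p$, sufficient dimension reduction seeks a $p\times q$ matrix $B$, with $q$ small, such that

$$Y\perp\!\!\!\perp X\mid B^TX.\tag{1}$$

The smallest column space with this property, when it exists, is the *central subspace*. An estimator is *exhaustive* if it recovers all of that space. We take $B$ to be a *frame*, that is, a matrix with orthonormal columns. We call the joint distribution of $B^TX$ and the response a *view*. Searching for informative views without assuming (1) is the problem of projection pursuit [13].

Sliced inverse regression [19], sliced average variance estimation [7] and the contour regression of Li, Zha and Chiaromonte [18] replace this search by an eigenvalue problem. The goals set out in [18] are exhaustiveness, $\sqrt n$-consistency, computational ease and robustness to nonellipticity. The first three are established there for elliptical predictors under an additional variance condition. The fourth is supported by a population argument and by simulation.

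Local and semiparametric methods [8, 15, 21, 26] dispense with ellipticity. Their theory is for fixed $p$, and they rely on $p$-dimensional smoothing or on solving nonconvex problems. Guarantees polynomial in $p$ have instead used the shape of the predictor distribution. They are available for Gaussian predictors [6, 9, 11] and spherical predictors [17], and log-concave predictors are studied in [12]; see also the survey [4].

Two kinds of result are known under a tail condition alone. The moments of a sub-Gaussian vector can be efficiently bounded up to constant factors [10], and polynomial regression predicts well for suitably regular low-dimensional targets [5]. Neither result locates a projection. To see why prediction is not enough, let $X=(Z,h(Z)U)$, where $Z$ is standard normal, $U$ is independent of $Z$ and uniform on the sphere of radius $\sqrt{p-1}$, and $1\le h\le2$. If $Y=h(Z)$, the norm of the last $p-1$ coordinates predicts $Y$ perfectly while ignoring the one relevant direction.

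Here we assume only that, for some constant $K$,

$$E\exp\{(\theta^TX)^2/K^2\}\le2\qquad\text{for all unit vectors }\theta.\tag{2}$$

The distribution of $X$ is otherwise unknown. It may be discrete, multimodal or concentrated on a curved surface. Our main result, Theorem 4.1, is that all $q$-dimensional views can be listed, to any fixed accuracy, in time polynomial in $p$. Theorem 4.2 then attains the four goals of [18] together, with computational ease understood as polynomial time. Theorem 5.1 shows that, under a standard complexity assumption, the main result fails for exponential tails. To our knowledge, no polynomial-time method for finding nearly optimal projections was previously known under (2) alone.

The argument generalizes the mechanism behind ellipticity. For a centered elliptical vector, the distribution of $u^TX$ is determined by one quadratic form in $u$. We show that under (2) its moments are controlled by polynomially many *quadratic maps*, whose ranges can be searched efficiently.

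Section 2 treats quadratic maps, and Section 3 reduces moments to them. Section 4 derives the estimators, Section 5 proves the hardness result, and Section 6 lists what remains open. Two technical proofs are in the Appendix.

**2. Quadratic maps.**

2.1. *Basic concepts.* We write $|\cdot|$, $\|\cdot\|$ and $|\cdot|_F$ for the Euclidean, operator and Frobenius norms, and $\mathbb B$ for the unit ball of $\mathbb R^p$, $p\ge2$. Constants $C,c>0$ may change from line to line. They depend on fixed parameters such as $K$, $q$, the accuracy and the failure probability, but never on $p$, $n$ or the distribution of $X$. Running times refer to real arithmetic, with eigendecompositions and semidefinite programs treated as polynomial-time operations.

For $u\in\mathbb R^p$ let $\tilde u=(1,u^T)^T$. A *quadratic map* is a function

$$Q(u)=(\tilde u^TH_1\tilde u,\ldots,\tilde u^TH_N\tilde u)$$

with symmetric matrices $H_i$. Its *size* is $\|\sum_iH_i^2\|^{1/2}$. By the Cauchy–Schwarz inequality, the size bounds $\|\sum_iy_iH_i\|$ for all $|y|\le1$. Squared size is subadditive when maps are concatenated. The scalar maps $b^Tu$ and $u^TMu$ have sizes at most $|b|$ and $\|M\|$.

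EXAMPLE 2.1. If $X$ consists of independent random signs, then $E(u^TX)^4=3|u|^4-2\sum_iu_i^4$. On $\mathbb B$ this is a Lipschitz function of $|u|^2$ and $(u_1^2,\ldots,u_p^2)$. The latter map has $p$ coordinates but size 1.

EXAMPLE 2.2. Let $D$ be a random matrix on a finite probability space. Then $u\mapsto u^TDu$ is a quadratic map into $L^2$. Its squared size is at most $\max(\|EDD^T\|,\|ED^TD\|)$, because $\{(D+D^T)/2\}^2\preceq(DD^T+D^TD)/2$.

2.2. *Searching the range.* The next theorem finds a representative for every approximate value of $Q$. Covering an image rather than a domain is an idea used in [3]. Gaussian rounding for quadratic maps appears in [2], and iterative enlargement of a subspace in [6, 11].

THEOREM 2.1. *Let $Q$ have size at most $\Lambda$, and let $\varepsilon,\gamma\in(0,1)$. There is $C=C(\Lambda,\varepsilon)$ such that, in time $(Np)^C\log(2/\gamma)$, one can compute a set $\mathcal N\subset\mathbb B$ of at most $p^C\log(2/\gamma)$ points with the following property. With probability at least $1-\gamma$, every $u\in\mathbb B$ has some $w\in\mathcal N$ with $|Q(w)-Q(u)|\le\varepsilon$.*

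PROOF. By scaling and repetition, it suffices to take $\Lambda=1$ and obtain accuracy $17\varepsilon$ with probability $1/4$.

(i) We first list target values. The convex set

$$\mathcal K=\{(\operatorname{tr}H_i\rho)_{i\le N}:\rho\succeq0,\ \operatorname{tr}\rho\le2\}$$

contains $Q(\mathbb B)$ and lies in the ball of radius 2. For a standard normal vector $g$, the matrix Gaussian series bound [24] gives

$$E\sup_{a\in\mathcal K}|g^Ta|\le2E\Big\|\sum_ig_iH_i\Big\|\le2\sqrt{2\log(2p+2)}.$$

Let $S$ be an $m\times N$ matrix with independent $N(0,1/m)$ entries. The matrix deviation inequality ([25], Theorem 9.1.1) states that, for any bounded set $\mathcal T$,

$$E\sup_{a\in\mathcal T}\big||Sa|-|a|\big|\le Cm^{-1/2}E\sup_{a\in\mathcal T}|g^Ta|.$$

Take $\mathcal T=\mathcal K-\mathcal K$ and $m=\lceil C\varepsilon^{-2}\log p\rceil$. The supremum on the left is then at most $\varepsilon$ with probability at least $1/2$.

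A cubic lattice gives an $\varepsilon$-net of the ball of radius 3 in $\mathbb R^m$ with $(C/\varepsilon)^m\le p^C$ points. For each net point $b$, minimize $|Sa-b|$ over $a\in\mathcal K$. The minimizers form a $4\varepsilon$-net of $\mathcal K$. We call them targets.

(ii) Fix a target $a$, and suppose that $|Q(u)-a|\le4\varepsilon$ for some $u\in\mathbb B$. Let $r=\lceil32/\varepsilon^2\rceil$. We may assume $p>r$, since otherwise a grid in $\mathbb B$ proves the theorem. Write $H^\circ$ for the lower right $p\times p$ block of $H$. For $z\in\mathbb B$ define

$$\mathcal K(z)=\{Q(z)+(\operatorname{tr}H_i^\circ\Sigma)_{i\le N}:0\preceq\Sigma\preceq I/r,\ \operatorname{tr}\Sigma\le1-|z|^2\}.$$

We grow a tree of subspaces with root $\{0\}$. At a node $V$, let $z$ range over the points of $\mathbb B$ in a cubic lattice of $V$ whose cells have diameter $\varepsilon$. For each $z$, compute the point $b\in\mathcal K(z)$ nearest to $a$. If $|a-b|\le8\varepsilon$, record $z$ and a matrix $\Sigma$ representing $b$. Otherwise put $y=(a-b)/|a-b|$ and $H=\sum_iy_iH_i$, and write

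$$y^T\{Q(z+x)-Q(z)\}=2h^Tx+x^TH^\circ x,\qquad|h|\le\sqrt2.$$

Create a child $V'$ by adjoining to $V$ the vector $h$ and eigenvectors for the $r$ largest eigenvalues of $H^\circ$.

Consider the lattice point $z$ obtained by rounding the coordinates of the projection $P_Vu$ toward zero, and suppose it creates a child. Let $x=u-P_Vu$. Then $|z|^2+|x|^2\le1$. Since $Q$ is 3-Lipschitz on $\mathbb B$, we have $|Q(z+x)-a|\le7\varepsilon$. Hence

$$y^TQ(z+x)>y^Tb+\varepsilon=\max_{b'\in\mathcal K(z)}y^Tb'+\varepsilon.$$

Let $\lambda$ be the positive part of the $r$th largest eigenvalue of $H^\circ$. The maximum is at least $y^TQ(z)+\lambda|x|^2$: take $\Sigma=0$ if $\lambda=0$, and otherwise take $|x|^2/r$ times the projection on the leading $r$ eigenvectors. On the other hand,

$$2h^Tx+x^TH^\circ x\le4|P_{V'}x|+\lambda|x|^2.$$

Therefore $|P_{V'}u|^2=|P_Vu|^2+|P_{V'}x|^2>|P_Vu|^2+\varepsilon^2/16$. It follows that some pair is recorded by depth $16/\varepsilon^2$. Up to that depth the tree has a bounded number of nodes.

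(iii) For each recorded pair draw $w'\sim N(z,\Sigma)$. Then $EQ(w')=b$ and

$$E|Q(w')-b|^2\le\|\Sigma\|\sum_i\{4|H_i\tilde z|^2+2\operatorname{tr}((H_i^\circ)^2\Sigma)\}\le10/r.$$

Also $E|w'|^2\le1$ and $\operatorname{var}|w'|^2\le6/r$. Thus, with probability at least $1/2$, both $|Q(w')-b|\le\varepsilon$ and $|w'|\le1+\varepsilon$. In that case $w=w'/\max(1,|w'|)$ satisfies $|Q(w)-a|\le13\varepsilon$.

Repeat each draw $C\log p$ times and let $\mathcal N$ contain all the resulting points. With probability at least $1/2$, this succeeds for every target within $4\varepsilon$ of $Q(\mathbb B)$. □

We shall call this algorithm polynomially many times. Since its cost is logarithmic in $1/\gamma$, all calls can be made to succeed with any prescribed probability less than 1.

**3. Reducing moments to quadratic maps.**

3.1. *The sample and auxiliary noise.* Fix an integer $k_0$ and $\kappa\in(0,1]$. Let $X$ satisfy (2), and put

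$$\xi=(X+\kappa G_0,G_1,\ldots,G_{k_0^2}),$$

where the $G_j$ are standard normal vectors in $\mathbb R^p$, independent of each other and of $X$. We refer to the first block as the data block and to the others as noise blocks.

Take $n$ independent copies of each block, and augment each noise sample by its negatives. Let $\Omega$ be the Cartesian product of these indexed samples, with the uniform distribution. Its cardinality is polynomial in $n$. We write $\hat E$ for expectation on $\Omega$ and $\|\cdot\|_r$ for the associated $L^r$ norm. Under $\hat E$ the blocks are independent, and each noise block has mean exactly zero.

The tail condition enters this section only through the next lemma, which is proved in the Appendix. Part (b) is a sample version of a familiar information bound; compare [23].

LEMMA 3.1. *Fix $\beta>0$. If $n\ge p^C$, then with probability at least $1-\beta$ both of the following hold, with $C_0$ depending only on $K$ and $k_0$.*

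(a) *For every unit vector $\theta$, $\|\theta^T\xi\|_{4k_0}\le C_0$.*

(b) *Let $\xi'$ be any collection of blocks, let $X_0=M\xi'\in\mathbb R^p$ with $\|M\|\le1$, and let $O$ be any linear function of $\xi$. Let $\mathcal I$ be the mutual information between $\xi'$ and $O$ under the population distribution. For any $T:\Omega\to[-1,1]$, let $m$ be the coordinatewise projection of $TX_0$, in $L^2(\Omega)$, on the polynomials in $O$ of degree at most $k_0$. Then $\hat E|m|^2\le C_0(1+\mathcal I)$.*

The lemma is uniform in $M$, $O$ and $T$, so these may depend on the sample. For the rest of the section we work on its event.

A *form of order $k$*, where $k\le k_0$, is a function

$$\Phi(u)=\hat E\Big[T\prod_{j=1}^ku^TX_j\Big],\qquad X_j=M_j\xi',\quad\|M_j\|\le1,\quad|T|\le1.$$

Here $T$ depends only on the coordinates of $\Omega$ belonging to $\xi'$, and at least $k^2$ noise blocks must lie outside $\xi'$. By Lemma 3.1(a) and Hölder's inequality, every form is $C$-Lipschitz on $\mathbb B$.

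3.2. *Splitting off a quadratic factor.* Adding strong independent noise to all factors but one does not change $\Phi$. The remaining factor can then be replaced by its regression on the noisy ones. This regression is small, because strong noise leaves little information. The terms that survive contain a factor $u^TG_j$, and averaging over $G_j$ turns them into quadratic forms. The argument is an analogue of the Katz–Trevisan bound for locally decodable codes [16], with Gaussian noise in place of subsampling.

Lemma 3.1(b) bounds only a trace. We therefore work on dyadic groups of eigenvectors of a weight matrix $\sigma$ and discard a subspace of small weight. For mutually orthogonal projections $P_0,\ldots,P_L$, write $P_{\mathcal J}=\sum_{l\in\mathcal J}P_l$ and $P_{\le l}=P_{[0,l]}$, with $P_l=0$ for $l<0$.

LEMMA 3.2. *Let $\Phi$ be a form of order $k\ge3$, and let $\varepsilon\in(0,1)$. There are constants $s$ and $\Lambda$ such that, given any $\sigma\succeq0$ of trace 1, the following can be computed in polynomial time:*

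- *mutually orthogonal projections $P_0,\ldots,P_L$ with sum $I$, where $\operatorname{rank}P_0\le2^s$ and $L\le\log_2p$;*
- *an orthogonal projection $\Pi$ with $\operatorname{tr}\sigma(I-\Pi)\le\varepsilon^2$;*
- *random matrices $D_{\alpha l}$ and random polynomials $R_{\alpha l}$ on $\Omega$, for $1\le\alpha\le k(k-1)$ and $1\le l\le L$, which involve only $2(k-1)$ further noise blocks.*

*They have these properties.*

(a) *$D_{\alpha l}=P_lD_{\alpha l}P_{(l-s,l]}$, and $\sum_{\alpha,l}\Pi\,\hat E(D_{\alpha l}D_{\alpha l}^T+D_{\alpha l}^TD_{\alpha l})\,\Pi\preceq\Lambda I$.*

(b) *$R_{\alpha l}(v)$ is a product of $k-2$ factors $v^TM\xi$ with $\|M\|\le\Lambda$. For $v\in\mathbb B$ and $l'<l$,*

$$\|R_{\alpha l}(v)-R_{\alpha l'}(v)\|_2\le\Lambda|P_{[l'-s,l]}v|.$$

(c) *For every $v\in\mathbb B$ with $\Pi v=v$,*

$$\Big|\Phi(v)-\Phi(P_0v)-\sum_{\alpha,l}\hat E[(v^TD_{\alpha l}v)R_{\alpha l}(v)]\Big|\le\varepsilon.$$

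PROOF. The integer $s$ is chosen at the end. Constants denoted by $C$ do not depend on $s$ or $\varepsilon$.

Order the eigenvectors of $\sigma$ by decreasing eigenvalue, and put $d_l=2^{s+l}$. Let $P_{\le l}$ project on the first $\min(d_l,p)$ of them, and let $L$ be the first index with $d_L\ge p$. Let $\mu_l$ be the largest eigenvalue of $\sigma$ on the range of $P_l$. For $l\ge1$, the preceding group has at least $d_l/4$ eigenvalues, each at least $\mu_l$. Hence

$$\sum_{l\ge1}\mu_ld_l\le4.\tag{3}$$

Telescoping gives

$$\Phi(v)-\Phi(P_0v)=\sum_{i=1}^k\sum_{l=1}^L\hat E\Big[T(v^TP_lX_i)\prod_{j\ne i}v^TP_{\le l-e_j}X_j\Big],\tag{4}$$

where $e_j=1$ for $j<i$ and $e_j=0$ for $j>i$. Fix $i$ and suppress it from the notation. Assign two unused noise blocks, denoted $G_j'$ and $G_j''$, to each $j\ne i$. The same $2(k-1)$ blocks can serve for all $i$. Define

$$X_j'=X_j+G_j',\qquad X_{jl}''=X_j'+2^sP_{(l-s,l]}G_j'',$$

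$$F_l=\prod_{j\ne i}v^TP_{\le l-e_j}X_j',\qquad F_l^*=\prod_{j\ne i}v^TP_{\le l-e_j}X_{jl}''.$$

The new blocks are independent and centered, so the $(i,l)$ term of (4) equals $\hat E[T(v^TP_lX_i)F_l^*]$. Since $F_l=0$ for $l<0$,

$$F_l^*=(F_l^*-F_{l-s})+\sum_{r=s}^l(F_{l-r}-F_{l-r-1}).\tag{5}$$

The first term is a polynomial of degree at most $k-1$ in $O_l=(P_{\le l}X_{jl}'')_{j\ne i}$. The $r$th summand is such a polynomial in $O_{lr}=(P_{\le l-r}X_j')_{j\ne i}$. Let $m_l$ and $m_{lr}$ be the projections of $TP_lX_i$ on the polynomials of degree at most $k_0$ in $O_l$ and $O_{lr}$, respectively. They do not depend on $v$ and are computed by least squares.

A signal $V$ observed with independent $N(0,\Sigma)$ noise has mutual information at most $\frac12E(V^T\Sigma^{-1}V)$. The information about $\xi'$ is therefore at most $C(2^{-s}+4^{-s})d_l$ in $O_l$, and at most $C2^{-r}d_l$ in $O_{lr}$. As $2^{-s}d_l\ge1$ and $2^{-r}d_l\ge1$, Lemma 3.1(b) gives

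$$\hat E|m_l|^2\le C2^{-s}d_l,\qquad\hat E|m_{lr}|^2\le C2^{-r}d_l.\tag{6}$$

By (5), the $(i,l)$ term of (4) equals

$$\hat E[(v^Tm_l)(F_l^*-F_l)]+\hat E[(v^Tm_l)(F_l-F_{l-s})]+\sum_{r=s}^l\hat E[(v^Tm_{lr})(F_{l-r}-F_{l-r-1})].\tag{7}$$

Consider the first term. Changing one factor at a time,

$$F_l^*-F_l=\sum_{j\ne i}2^s(v^TP_{(l-s,l-e_j]}G_j'')R_{\alpha l}(v),\qquad\alpha=(i,j).$$

Here $R_{\alpha l}$ is the product of the factors of $F_l^*$ with index below $j$ and those of $F_l$ with index above $j$. It does not involve $G_j''$. Let $\hat E_j$ denote averaging over that block alone, and set

$$D_{\alpha l}=2^s\,\hat E_j[m_l(G_j'')^T]\,P_{(l-s,l-e_j]}.$$

The first term of (7) is then exactly $\sum_{j\ne i}\hat E[(v^TD_{\alpha l}v)R_{\alpha l}(v)]$.

The first assertion of (a) holds because $m_l=P_lm_l$. Corresponding factors of $R_{\alpha l}$ and $R_{\alpha l'}$ differ only through $P_{[l'-s,l]}v$. Thus (b) follows from Hölder's inequality and Lemma 3.1(a), for $\Lambda$ large in terms of $s$. That lemma also gives $|\hat E_j[\phi G_j'']|^2\le C\hat E_j\phi^2$ for scalar $\phi$. Applying this to each coordinate of $m_l$ yields

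$$\hat E|D_{\alpha l}|_F^2\le C2^sd_l.\tag{8}$$

We now construct $\Pi$. Let

$$N_1=\sum_{i,l}\Big(\hat Em_lm_l^T+\sum_{r=s}^l2^{r/2}\hat Em_{lr}m_{lr}^T\Big),\qquad N_2=\sum_{\alpha,l}\hat E(D_{\alpha l}D_{\alpha l}^T+D_{\alpha l}^TD_{\alpha l}).$$

The $l$th summand of $N_1$ is supported on the range of $P_l$. By (3) and (6), $\operatorname{tr}\sigma N_1\le a_1:=C2^{-s/2}$. The $l$th summand of $N_2$ is supported on the range of $P_{(l-s,l]}$. By (3) and (8),

$$\operatorname{tr}\sigma N_2\le C2^s\Big(\sum_{l\le s}d_l+\sum_{l>s}\mu_{l-s}d_l\Big)\le a_2:=C8^s.$$

Let $\Pi$ be the spectral projection of $N_1/a_1+N_2/a_2$ for the interval $[0,2/\varepsilon^2]$. Then $\operatorname{tr}\sigma(I-\Pi)\le\varepsilon^2$, and $\Pi N_t\Pi\preceq(2a_t/\varepsilon^2)I$ for $t=1,2$. This proves (a).

It remains to bound the last two terms of (7). Hölder's inequality gives $\|F_l-F_{l'}\|_2\le C|P_{[l',l]}v|$ for $l'<l$. By the Cauchy–Schwarz inequality, the sum of those terms over $i$ and $l$ is at most

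$$C(v^TN_1v)^{1/2}\Big(\sum_l|P_{[l-s,l]}v|^2+\sum_{r\ge s}2^{-r/2}\sum_l|P_{[l-r-1,l-r]}v|^2\Big)^{1/2}\le\frac{C\sqrt s\,2^{-s/4}}{\varepsilon}$$

in absolute value. For large $s$ this is at most $\varepsilon$, which proves (c). □

3.3. *Control of all moments.* Say that a list $\mathcal Q$ of quadratic maps *controls $\Phi$ within $\varepsilon$* if every $u\in\mathbb B$ has some $Q\in\mathcal Q$ such that

$$w\in\mathbb B,\quad|Q(w)-Q(u)|\le1\quad\Longrightarrow\quad|\Phi(w)-\Phi(u)|\le\varepsilon.$$

THEOREM 3.1. *Fix $\varepsilon,\beta>0$. Given a form $\Phi$, one can compute in polynomial time a list of quadratic maps of size at most $C$ that, with probability at least $1-\beta$, controls $\Phi$ within $\varepsilon$.*

PROOF. We use induction on the order $k$. For $k\le2$, the single map $\Phi/\varepsilon$ suffices. Let $k\ge3$. It is enough to obtain control within $C\varepsilon$, with $C$ independent of $\varepsilon$.

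(i) We choose $\sigma$ by matrix multiplicative weights [1]. Start with $S_0=0$. At step $t$, apply Lemma 3.2 with $\sigma=e^{S_{t-1}}/\operatorname{tr}e^{S_{t-1}}$. Call the resulting projection $\Pi_t$, and put $S_t=S_{t-1}+I-\Pi_t$. The Golden–Thompson inequality gives

$$\operatorname{tr}e^{S_t}\le\operatorname{tr}[e^{S_{t-1}}\{I+(e-1)(I-\Pi_t)\}]\le(1+2\varepsilon^2)\operatorname{tr}e^{S_{t-1}}.$$

After $t_0=\lceil\varepsilon^{-2}\log p\rceil$ steps, $\|S_{t_0}\|\le3\varepsilon^2t_0$. Hence every $u\in\mathbb B$ has some $t\le t_0$ with $|u-\Pi_tu|^2\le3\varepsilon^2$. Fix $u$ and such a $t$, and use the objects constructed at that step.

(ii) We next reduce the number of terms in Lemma 3.2(c) to a constant. Let $\eta>0$. The numbers $\omega_l=|P_{[l-s,l]}\Pi u|^2$ sum to at most $s+1$. Greedily partition $\{1,\ldots,L\}$ into intervals $\mathcal J$, each of which is a singleton or has $\sum_{l\in\mathcal J}\omega_l\le\eta^2$. Two consecutive intervals have total weight above $\eta^2$, so there are at most $1+2(s+1)/\eta^2$ intervals. Define

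$$\mathcal J^+=[\min\mathcal J-s,\max\mathcal J],\qquad Q_{\alpha\mathcal J}(w)=\sum_{l\in\mathcal J}w^T\Pi D_{\alpha l}\Pi w,\qquad R_{\alpha\mathcal J}(w)=R_{\alpha,\min\mathcal J}(\Pi w).$$

The band structure in Lemma 3.2(a) implies

$$\Big|\sum_{l\in\mathcal J}D_{\alpha l}x\Big|^2=\sum_{l\in\mathcal J}|D_{\alpha l}x|^2,\qquad\Big|\sum_{l\in\mathcal J}D_{\alpha l}^Tx\Big|^2\le s\sum_{l\in\mathcal J}|D_{\alpha l}^Tx|^2.$$

By Example 2.2, $Q_{\alpha\mathcal J}$ is a quadratic map into $L^2(\Omega)$ of size at most $\sqrt{s\Lambda}$. Moreover, for $v=\Pi w$ with $w\in\mathbb B$,

$$\sum_l\|v^TD_{\alpha l}v\|_2\le\sum_l(\hat E|D_{\alpha l}^Tv|^2)^{1/2}|P_{(l-s,l]}v|\le\sqrt{s\Lambda}.$$

Take $\eta$ small in terms of $\varepsilon$, $s$ and $\Lambda$. Then Lemma 3.2(b) and (c) give

$$\Big|\Phi(\Pi w)-\Phi(P_0\Pi w)-\sum_{\alpha,\mathcal J}\hat E[Q_{\alpha\mathcal J}(w)R_{\alpha\mathcal J}(w)]\Big|\le2\varepsilon\tag{9}$$

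whenever $w\in\mathbb B$ and $|P_{\mathcal J^+}\Pi w|^2\le2\eta^2$ for every nonsingleton $\mathcal J$.

(iii) We now replace each quadratic factor by a fixed weight. Let $\tau>0$. Apply Theorem 2.1 to $Q_{\alpha\mathcal J}$ with accuracy $\tau$. Among the values of this map on the resulting net is a function $a$ with $\|a-Q_{\alpha\mathcal J}(u)\|_2\le\tau$. Define

$$\Phi_{\alpha\mathcal J}(w)=\hat E[a\,\mathbf 1(|a|\le\tau^{-2})R_{\alpha\mathcal J}(w)].$$

The norms $\|a\|_2$ and $\|R_{\alpha\mathcal J}(w)\|_4$ are bounded independently of $\tau$. Hölder's and Chebyshev's inequalities therefore show that

$$\|Q_{\alpha\mathcal J}(w)-a\|_2\le2\tau\quad\Longrightarrow\quad\big|\hat E[Q_{\alpha\mathcal J}(w)R_{\alpha\mathcal J}(w)]-\Phi_{\alpha\mathcal J}(w)\big|\le C'\tau,\tag{10}$$

with $C'$ independent of $\tau$.

The function $\Phi_{\alpha\mathcal J}$ is a constant multiple of a form of order $k-2$, since at least $k^2-2(k-1)\ge(k-2)^2$ noise blocks remain unused. By induction we obtain a list controlling it within $\tau$. Let $Q'_{\alpha\mathcal J}$ be the member of that list appropriate to $u$.

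Let $Q(w)$ be the concatenation, over all $\alpha$ and $\mathcal J$, of

$$\frac{|w-\Pi w|^2}{\varepsilon^2},\qquad\frac{P_0\Pi w}{\varepsilon},\qquad\frac{|P_{\mathcal J^+}\Pi w|^2}{\eta^2},\qquad\frac{Q_{\alpha\mathcal J}(w)}{\tau},\qquad Q'_{\alpha\mathcal J}(w).$$

Its size is bounded, because $P_0$ has bounded rank and the number of pieces is bounded. Suppose $w\in\mathbb B$ and $|Q(w)-Q(u)|\le1$. Then $|w-\Pi w|\le2\varepsilon$ and $|P_0\Pi(w-u)|\le\varepsilon$, and (9) and (10) apply to both $u$ and $w$. Since $\Phi$ is Lipschitz,

$$|\Phi(w)-\Phi(u)|\le C\varepsilon+\sum_{\alpha,\mathcal J}(2C'+1)\tau.$$

Choose $\tau$ so that the last sum is at most $\varepsilon$.

The construction of $Q$ depended on $u$ only through $t$, the partition, and a bounded number of choices from lists of polynomial length. Enumerating all these choices gives the required list. □

**4. Exhaustive estimation.**

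4.1. *Listing all views.* Let $W\in[-1,1]^J$ be a response, with $J$ fixed. For an unbounded $Y$ we may use $W=\tanh Y$, which loses no information, or a vector of slice indicators. Let $\nu_B$ be the distribution of $(B^TX,W)$. We compare views by the Wasserstein distance $d_1$, the largest difference in expectation of a 1-Lipschitz function.

THEOREM 4.1. *For all $K,q,J$ and $\varepsilon,\beta\in(0,1)$ there are a constant $C$ and an algorithm with the following property. Let $(X,W)$ have any distribution for which* (2) *holds. Using at most $p^C$ independent observations and time $p^C$, the algorithm returns a list $\mathcal A$ of $p\times q$ frames such that, with probability at least $1-\beta$,*

$$\sup_B\ \min_{A\in\mathcal A}\ d_1(\nu_A,\nu_B)\le\varepsilon,$$

*where the supremum is over all $p\times q$ frames.*

PROOF. The distributions on $\mathbb R^{q+J}$ satisfying (2) with a given constant form a $d_1$-compact set. On this set the moments are continuous and separate points. Hence there are $k_0$ and $\eta\in(0,\varepsilon/2)$ such that two such distributions are within $\varepsilon$ whenever their moments of order at most $k_0$ differ by at most $3\eta$. We use a constant large enough to cover $(A^T(X+\varepsilon G_0),W)$ for all $|A|_F\le\sqrt q$.

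Replacing $X$ by $X+\varepsilon G_0$ moves each view by at most $\varepsilon\sqrt q$. Identify a $p\times q$ matrix $A$ with $\operatorname{vec}(A)/\sqrt q$, so that frames lie in the unit ball of $\mathbb R^{pq}$. Apply Section 3 in dimension $pq$, with $X$ padded by zeros and $\kappa=\varepsilon$.

Each sample moment of $(A^T(X+\varepsilon G_0),W)$ of order at most $k_0$ is a constant multiple of a form. Its weight $T$ is a monomial in $W$, and each $M_j$ places the predictor in one column. For $n\ge p^C$, Chebyshev's inequality applied to the coefficients shows that these moments are uniformly within $\eta$ of their population values, with probability as close to 1 as required.

By Theorem 3.1, compute a list controlling each sample moment within $\eta$. For every choice of one map from each list, concatenate the chosen maps with $A\mapsto A^TA/\eta$. Apply Theorem 2.1 to the concatenation with accuracy $1/2$.

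For every frame $B$, some resulting matrix $A'$ has $\|A'^TA'-I\|\le\eta$ and population moments within $3\eta$ of those for $B$. Retain the matrices satisfying the first condition, and replace each by $A'(A'^TA')^{-1/2}$. This changes it by at most $\eta$ in operator norm. The resulting list has accuracy $C\varepsilon$, with $C$ depending only on $K$ and $q$. Rescaling $\varepsilon$ completes the proof. □

The theorem also covers every standardized elliptical predictor, however heavy its tails. Such a predictor is a random multiple of an independent uniform point on a sphere. Consequently $X\mathbf 1(|X|\le\sqrt p/\varepsilon)$ satisfies (2) with $K=C/\varepsilon$, and this truncation moves each view by at most $\varepsilon\sqrt q$.

4.2. *The best $q$-index fit.* Let $\mathcal G$ be the class of functions $\mathbb R^q\to[-1,1]^J$ with a given Lipschitz constant. The next result does not assume model (1).

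COROLLARY 4.1. *Fix $\varepsilon,\beta>0$. Under* (2), *one can compute, with sample size and time polynomial in $p$, a frame $\hat B$ and a function $\hat g\in\mathcal G$ such that, with probability at least $1-\beta$,*

$$E|W-\hat g(\hat B^TX)|^2\le\inf_B\inf_{g\in\mathcal G}E|W-g(B^TX)|^2+\varepsilon.$$

*The expectations are over a new observation.*

PROOF. The losses $(z,w)\mapsto|w-g(z)|^2$ are uniformly bounded and uniformly Lipschitz. Restricting $B$ to a sufficiently accurate list from Theorem 4.1 therefore raises the infimum by at most $\varepsilon/3$. By (2) and the Arzelà–Ascoli theorem, restricting $g$ to a suitable fixed finite subset of $\mathcal G$ costs at most another $\varepsilon/3$. Minimize the empirical loss over the remaining pairs on $C\log p$ new observations, and apply Hoeffding's inequality. □

4.3. *Recovery of the central subspace at the $\sqrt n$-rate.* Suppose now that (1) holds, that $q$ is known and that $p\ge2q$. As in [18], we measure error by $\operatorname{dist}(A,B)=\|AA^T-BB^T\|$. Two assumptions identify $\operatorname{span}(B)$. In this subsection constants may also depend on the quantities appearing in them.

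ASSUMPTION 4.1. There are $c_0,R>0$ such that, for every $p\times2q$ frame $M$, the distribution of $M^TX$ dominates $c_0$ times Lebesgue measure on the ball $\{|x|\le R\}$.

ASSUMPTION 4.2. For a known transformation $W=t(Y)\in[-1,1]^J$, the function $f(z)=E(W\mid B^TX=z)$ is Lipschitz. There is no direction along which $f$ is constant throughout the ball $\{|z|<R\}$.

EXAMPLE 4.1. Let $X$ be any mixture of normal distributions whose means are bounded in norm and whose covariance eigenvalues lie in a fixed compact subset of $(0,\infty)$. The number of components is unrestricted. Then (2) and Assumption 4.1 hold uniformly in $p$, although the linearity and constant variance conditions generally fail.

The refinement step is a Gauss–Newton update, close in spirit to structural adaptation [15]. Its proof is in the Appendix.

LEMMA 4.1. *Suppose that* (1), (2) *and Assumptions* 4.1 *and* 4.2 *hold, and that $f$ has bounded continuous derivatives up to an integer order $r\ge\max(2,q/2)$. There are constants $\delta_0$ and $C$ with the following property. Given a frame $A$ with $\delta=\operatorname{dist}(A,B)\le\delta_0$ and $2m$ new observations, where $m\ge Cp$, one can compute in polynomial time a frame $A^+$ such that*

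$$E[\operatorname{dist}(A^+,B)^2\mathbf 1_{\mathcal E}]\le\delta^2/4+Cp/m$$

*for an event $\mathcal E$ of probability at least $1-C/m$.*

THEOREM 4.2. *Suppose that* (1), (2) *and Assumptions* 4.1 *and* 4.2 *hold, and fix $\beta>0$. Then $\operatorname{span}(B)$ is the only subspace of dimension at most $q$ satisfying* (1). *In particular, it is the central subspace whenever the latter exists.*

(a) *For each fixed $\varepsilon>0$, there is an estimator with sample size and running time polynomial in $p$ such that $\operatorname{dist}(\hat B,B)\le\varepsilon$ with probability at least $1-\beta$.*

(b) *If $f$ is as smooth as in Lemma* 4.1, *there is an estimator with running time polynomial in $n$ such that, for all $n\ge p^C$,*

$$\Pr\{\operatorname{dist}(\hat B,B)\le C\sqrt{p/n}\}\ge1-\beta.$$

*The estimators depend on $f$ and on the distribution of $X$ only through numerical tuning constants.*

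PROOF. Given a frame $A$, choose a $p\times2q$ frame $M$ whose span contains those of $A$ and $B$. Put $A_0=M^TA$ and $B_0=M^TB$. For any $g$, Assumption 4.1 gives

$$E|W-g(A^TX)|^2-E|W-f(B^TX)|^2\ge c_0\inf_h\int_{|x|\le R}|f(B_0^Tx)-h(A_0^Tx)|^2\,dx.\tag{11}$$

By rotation we may hold $A_0$ fixed. The right-hand side is then continuous in $B_0$.

Suppose it vanishes. Then the continuous function $f(B_0^Tx)$ is constant in the ball along every $v\perp\operatorname{span}(A_0)$. Assumption 4.2 forces $B_0^Tv=0$, so the two spans coincide. This proves uniqueness. By compactness, the right-hand side of (11) is bounded below by a positive constant when $\operatorname{dist}(A,B)\ge\varepsilon$. Part (a) now follows from Corollary 4.1, with $\mathcal G$ chosen to contain $f$.

For (b), apply (a) to half of the sample, with accuracy $\varepsilon\le\delta_0$ and failure probability $\beta/3$. Then apply Lemma 4.1 successively with $m_t=2^tC_1p$ for $t=1,\ldots,t_1$, where $t_1$ is as large as the remaining half permits. Thus $m_{t_1}\ge n/16$.

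Let $\delta_t$ be the error after step $t\ge1$. Let $\mathcal F_t$ be the event that the initial estimate succeeds, that the events of Lemma 4.1 occur through step $t$, and that all earlier errors are at most $\delta_0$. Induction gives

$$b_t:=E[\delta_t^2\mathbf 1_{\mathcal F_t}]\le4^{-t}\varepsilon^2+2Cp/m_t.$$

For $\varepsilon$ small and $C_1$ large,

$$\Pr(\mathcal F_{t_1}^c)\le\beta/3+\sum_t(C/m_t+b_t/\delta_0^2)\le2\beta/3.$$

Finally $b_{t_1}\le Cp/n$, and Markov's inequality completes the proof. □

The order $\sqrt{p/n}$ is the one known to be minimax for the models treated by sliced inverse regression [20].

**5. Hardness under exponential tails.** We now show that (2) cannot be weakened to exponential tails in Theorem 4.1 or Corollary 4.1. The randomized exponential time hypothesis asserts that no bounded-error algorithm decides satisfiability of 3-SAT formulas with $N$ clauses in time $e^{o(N)}$.

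We use the following result of Harrow and Montanaro [14]. Fix $\eta>0$. From such a formula one can construct, in time $\exp\{\sqrt N(\log N)^{O(1)}\}$, an operator $0\preceq H\preceq I$ on $\mathbb C^d\otimes\mathbb C^d$, with $d$ obeying the same bound. The maximum of its quadratic form over unit product vectors is 1 if the formula is satisfiable, and is at most $\eta^2$ otherwise.

THEOREM 5.1. *Assume the randomized exponential time hypothesis. Consider pairs $(X,Y)$ with $EX=0$, $\operatorname{var}(X)=I$, $Ee^{|\theta^TX|}\le4$ for all unit $\theta$, and $Y$ uniform on $\{-1,1\}$. Let*

$$\mathcal R=\inf_{|b|=1}\inf_gE\{Y-g(b^TX)\}^2,$$

*where $g$ ranges over the* 1-*Lipschitz functions into $[-1,1]$. There is an absolute constant $c>0$ such that, for all $\varepsilon\in(0,c)$ and $\gamma\in(0,1)$, no bounded-error algorithm with access to samples distinguishes $\mathcal R\le1-c$ from $\mathcal R\ge1-\varepsilon$ in time $p^{O((\log p)^{1-\gamma})}$.*

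PROOF. Let $\mathcal S$ be the eigenspace of $H$ for the eigenvalue 1, regarded as a space of $d\times d$ complex matrices. If the formula is satisfiable, $\mathcal S$ contains a matrix of rank one. Otherwise $\|M\|\le\eta|M|_F$ for all $M\in\mathcal S$. We may assume $\mathcal S\ne\{0\}$ and identify it with $\mathbb R^p$, where $p\le2d^2$.

Given $Y=-1$, let $X\sim N(0,I)$. Given $Y=1$, define $X$ by

$$\langle M,X\rangle=\sqrt2\operatorname{Re}(\zeta_1^TM\zeta_2),\qquad M\in\mathcal S,$$

where $\zeta_1,\zeta_2$ are independent standard complex normal vectors. This distribution can be sampled in time polynomial in $d$.

Let $|M|_F=1$, and let $s_i$ be the singular values of $M$. By unitary invariance, given $Y=1$ the variable $\langle M,X\rangle$ is distributed as $\sum_is_iL_i$. Here the $L_i$ are independent Laplace variables with characteristic function $(1+t^2/2)^{-1}$. This sum is symmetric, has variance 1, and satisfies $E\exp(\sum_is_iL_i)=\prod_i(1-s_i^2/2)^{-1}\le2$. The conditions on $X$ follow.

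If $M$ has rank one, then

$$E[Y\cos(\sqrt2\langle M,X\rangle)]=a:=\tfrac12(\tfrac12-e^{-1})>0.$$

Taking $g(z)=a\cos(\sqrt2z)$ gives $\mathcal R\le1-a^2$. Put $c=a^2$.

If the formula is unsatisfiable, the Berry–Esseen bound in Wasserstein distance gives

$$d_1\Big(\sum_is_iL_i,\ N(0,1)\Big)\le C\sum_is_i^3\le C\eta$$

for every unit $M\in\mathcal S$. Hence $E[Yg(\langle M,X\rangle)]\le C\eta/2$ for every admissible $g$, and $\mathcal R\ge1-C\eta$. Choose $\eta\le\varepsilon/C$.

An algorithm with the stated running time would then decide satisfiability in time $\exp\{N^{1-\gamma/2}(\log N)^{O(1)}\}=e^{o(N)}$. □

**6. Conclusions.** For fixed structural dimension and accuracy, Gaussian tails make the search over projections a polynomial-time problem, whatever the shape of the predictor distribution. The further assumptions of Section 4.3 are used only to identify the subspace and to obtain the $\sqrt n$-rate.

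The results concern feasibility. The exponent of $p$ grows quickly with $q$ and $1/\varepsilon$, and the algorithm is not a practical substitute for contour regression. Some growth of the exponent is to be expected even for Gaussian predictors, in view of the low-degree and statistical query lower bounds in [9, 11].

Two questions remain open. We do not know whether polynomial time suffices for tails of order $\exp(-|x|^\alpha)$ with $1<\alpha<2$. Also, Theorem 5.1 concerns the best fit without a model. It does not decide whether exponential tails suffice when (1) holds exactly.

## APPENDIX

PROOF OF LEMMA 3.1. The vector $\xi$ satisfies (2) with a constant $K'$ depending only on $K$. In the setting of (b), let $k(O)$ be the Kullback–Leibler divergence of the conditional distribution of $\xi'$ given $O$ from its marginal distribution. Then $Ek(O)=\mathcal I$. The variational formula for this divergence gives

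$$E[(\theta^TX_0)^2\mid O]\le K'^2\{k(O)+\log2\}$$

simultaneously for all unit $\theta$. By the Cauchy–Schwarz inequality, every square-integrable vector function $F$ of $O$ satisfies

$$E|X_0^TF|\le K'(1+\mathcal I)^{1/2}(E|F|^2)^{1/2}.\tag{12}$$

We transfer this bound to $\Omega$. For a polynomial $h$ in $\xi$ of degree at most $4k_0$, let $[h]$ be the Euclidean norm of its monomial coefficients. We first claim that

$$[h]^2\le p^CEh(\xi)^2.\tag{13}$$

In distribution, $\xi=\xi^\circ+\kappa G$, where $G$ is standard normal and independent of $\xi^\circ$. Also $|\xi^\circ|\le C\sqrt p$ with probability at least $1/2$. For fixed $x$ with $|x|\le C\sqrt p$, the squared Hermite coefficients of $h(x+\kappa\,\cdot)$ sum to $Eh(x+\kappa G)^2$. The monomial coefficients of $h$ are obtained from these by a matrix whose dimensions and entries are bounded by $p^C$. Averaging over $\xi^\circ$ proves (13).

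Next, the uniform distribution on $\Omega$ is an average of empirical distributions, each based on $n$ independent copies of $\xi$. To see this, average over cyclic shifts and sign changes of the separate noise samples. Jensen's inequality, symmetrization and the contraction principle therefore give

$$E\sup_{[h]\le1}\Big\{|\hat Eh-Eh|+\big|\hat E|h|-E|h|\big|\Big\}\le p^C/\sqrt n.$$

For any prescribed $C_1$, a polynomial sample size makes this supremum at most $p^{-C_1}$ with probability at least $1-\beta$. Taking $h=(\theta^T\xi)^{4k_0}$ proves (a).

Let $F$ be a vector polynomial in $O$ of degree at most $k_0$. It is also a polynomial in $\xi$. By (13),

$$[\,|F|^2\,]\le p^CE|F|^2,\qquad[X_0^TF]\le p^C(E|F|^2)^{1/2}.$$

For $C_1$ large, it follows that

$$E|F|^2\le2\hat E|F|^2,\qquad\hat E|X_0^TF|\le E|X_0^TF|+(E|F|^2)^{1/2}.$$

Take $F$ to be a polynomial representing $m$. Together with (12), these bounds give

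$$\hat E|m|^2=\hat E[TX_0^Tm]\le\hat E|X_0^Tm|\le C(1+\mathcal I)^{1/2}(\hat E|m|^2)^{1/2},$$

which proves (b). □

PROOF OF LEMMA 4.1. Put

$$O=A^TB,\qquad\Gamma=BO^{-1}-A,\qquad U=A^TX,\qquad g(u)=f(O^Tu).$$

For small $\delta$, the matrix $O$ is within $\delta^2$ of an orthogonal matrix, $A^T\Gamma=0$ and $|\Gamma|_F\le C\delta$. Moreover $f(B^TX)=g(U+\Gamma^TX)$. Both fits below use only the observations with $|U|\le R$.

(i) We first estimate the Jacobian $\nabla g$. On $\{|u|\le R\}$, the function $g$ belongs to a fixed ball of $C^2$, which is precompact in $C^1$. Choose $\hat g$ by least squares on the first $m$ observations from a finite $\tau$-net of this ball in the $C^1$ norm.

We have $E|f(B^TX)-g(U)|^2\le C\delta^2$. Chebyshev's inequality and Assumption 4.1 therefore show that, with probability at least $1-C_\tau/m$,

$$\int_{|u|\le R}|\hat g-g|^2\,du\le C(\tau+\delta^2).$$

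On a precompact subset of $C^1$, convergence to zero in $L^2$ implies convergence in $C^1$. So for any $\eta>0$ we may choose $\tau$ and $\delta_0$ such that $\|\nabla\hat g-\nabla g\|\le\eta$ throughout the ball. Condition on such a $\hat g$. The constants in (ii) and (iii) do not depend on $\eta$, provided that it is small.

(ii) Partition the ball by a cubic grid of side $h\asymp m^{-1/q}$ into at most $c_2m$ cells. Let $\mathcal H$ be the space of $\mathbb R^J$-valued functions that are polynomials of degree less than $r$ on each cell. On the second sample, minimize

$$\sum_i|W_i-\phi(U_i)-\nabla\hat g(U_i)\Delta^TX_i|^2$$

over $\phi\in\mathcal H$ and $p\times q$ matrices $\Delta$ with $A^T\Delta=0$. Call the minimizing matrix $\hat\Gamma$, and let $A^+$ be a frame for $\operatorname{span}(A+\hat\Gamma)$.

We bound the design from below by the small-ball method [22]. By Assumption 4.2 and compactness, there is $c_1>0$ with the following property. For each unit $a\in\mathbb R^q$, some ball of radius $c_1$ inside $\{|u|\le R-c_1\}$ has $|\nabla\hat g(u)a|_\infty\ge c_1$ throughout.

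Let $|\Delta|_F=1$, with singular value decomposition $\Delta=\sum_{j\le q}s_je_ja_j^T$. Here the $e_j$ are orthonormal and orthogonal to $A$, and $s_1\ge q^{-1/2}$. Put $x_j=e_j^TX$. Restrict $U$ to the ball associated with $a_1$, and restrict each $|x_j|$ to be at most $c_1/\sqrt q$. For fixed $U,x_2,\ldots,x_q$, the condition

$$|\nabla\hat g(U)\Delta^TX+\phi(U)|_\infty\le c$$

confines $x_1$ to an interval of length at most $2c\sqrt q/c_1$. By Assumption 4.1, for a small enough $c$ and all such $\Delta$ and $\phi$,

$$\Pr\{|U|\le R,\ |\nabla\hat g(U)\Delta^TX+\phi(U)|_\infty>c\}\ge c.$$

Each of these events is a union of $2J$ positivity sets of functions from a linear space of dimension at most $C(p+c_2m)$. Their VC dimension is therefore at most $C(p+c_2m)$. Take $c_2$ small and $m/p$ large. The VC inequality shows that, with probability at least $1-C/m$, every such event has empirical frequency at least $c/2$. By homogeneity,

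$$\sum_i|\nabla\hat g(U_i)\Delta^TX_i+\phi(U_i)|^2\ge c^3m|\Delta|_F^2/2\tag{14}$$

for all admissible $\Delta$ and $\phi$. Let $\mathcal E$ be the event that (i) succeeds and (14) holds. It does not involve the responses in the second sample.

(iii) Let $\phi_0\in\mathcal H$ be a piecewise Taylor polynomial of $g$. For $|U_i|\le R$ write

$$W_i=\phi_0(U_i)+\nabla\hat g(U_i)\Gamma^TX_i+\rho_i+\epsilon_i,\qquad\epsilon_i=W_i-f(B^TX_i).$$

By Taylor's theorem and (2),

$$E[|\rho_i|^2\mathbf 1(|U_i|\le R)]\le C(h^{2r}+\eta^2\delta^2+\delta^4).$$

Also $h^{2r}\le C/m$, since $2r\ge q$.

On $\mathcal E$, the error $\hat\Gamma-\Gamma$ is a linear function of the vector $(\rho_i+\epsilon_i)_i$. This linear map has rank at most $pq$ and, by (14), operator norm at most $C/\sqrt m$. Given the predictors, the $\epsilon_i$ are independent, centered and bounded. Consequently,

$$E[|\hat\Gamma-\Gamma|_F^2\mathbf 1_{\mathcal E}]\le C(\eta^2\delta^2+\delta^4+p/m).$$

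Finally, $(I-A^+A^{+T})B=(I-A^+A^{+T})(\Gamma-\hat\Gamma)O$, so $\operatorname{dist}(A^+,B)\le\|\hat\Gamma-\Gamma\|$. Choosing $\eta$ and then $\delta_0$ small proves the lemma. □
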